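\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=3em,itemsep=0.2em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\ceil}[1]{\lceil #1\rceil}
\newcommand{\calN}{\mathcal N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} #2\par\nobreak\smallskip}

\title{\large\bfseries Graphs with no $K_t$ minor are $2.37t$-choosable for large $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

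\begin{abstract}
The linear list Hadwiger conjecture, recently proved by OpenAI, states that $K_t$-minor-free graphs are $O(t)$-choosable. Steiner showed that lists of size $(2-o(1))t$ may be necessary. We prove that lists of size $(\rho+o(1))t$ suffice, where $\rho=(3+\sqrt3)/2<2.37$. For large $t$, this determines the maximum choice number of a $K_t$-minor-free graph to within a factor of $1.19$. The bound is also new for ordinary coloring. The proof combines a randomized version of the Reed--Seymour decomposition with a reduction to small graphs that loses only $o(t)$ colors.
\end{abstract}

\section{Introduction}\label{sec:intro}

Graphs in this paper are finite and have no loops or parallel edges. A \emph{$K_t$ model} in a graph is a family of $t$ disjoint nonempty vertex sets, called \emph{branch sets}, that induce connected subgraphs and are pairwise joined by edges. A graph with no such model is \emph{$K_t$-minor-free}.

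Hadwiger~\cite{Had} conjectured that $t-1$ colors suffice for every $K_t$-minor-free graph. The upper bound $O(t\sqrt{\log t})$ of Kostochka~\cite{Kos} and Thomason~\cite{Tho} was lowered in~\cite{NPS,DP,LL}, and Norin and Steiner~\cite{NS} reached $O(t)$. The conjecture itself was disproved by OpenAI~\cite{OAIc}, and a variant of that construction due to Ryan needs $(3/2-o(1))t$ colors (see~\cite{PW}). For fractional coloring, Reed and Seymour~\cite{RS} proved the upper bound $2(t-1)$.

Given a \emph{list assignment} $L$, which specifies a set $L(v)$ of colors for each vertex $v$, a graph is \emph{$L$-colorable} if it has a proper coloring that gives each $v$ a color from $L(v)$. It is \emph{$k$-choosable} if this is possible whenever all lists have at least $k$ colors. The least such integer $k$ is its \emph{choice number}.

Kawarabayashi and Mohar~\cite{KM} conjectured that $K_t$-minor-free graphs are $O(t)$-choosable. This was proved by OpenAI~\cite{OAIl}, and Gu and Xu~\cite{GX} found a shorter proof. Neither paper gives an explicit constant. Postle and Wood~\cite{PW} obtained the constant $219$ for list coloring and $200$ for ordinary coloring, and a later version of their paper lowers the latter to $30$. In the other direction, Steiner~\cite{Ste} constructed $K_t$-minor-free graphs with choice number at least $(2-o(1))t$. Postle and Wood ask for the optimal constants. We study the asymptotic form of their question for list coloring.

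\begin{problem}\label{prob}
Find the least $c$ such that every $K_t$-minor-free graph is $(c+o(1))t$-choosable.
\end{problem}

\begin{theorem}\label{thm:main}
Let $\rho=(3+\sqrt3)/2=2.366\ldots$. For every $\eps>0$ and every sufficiently large integer $t$, every $K_t$-minor-free graph is $(\rho+\eps)t$-choosable.
\end{theorem}

Thus the constant in Problem~\ref{prob} lies between $2$ and $2.37$, and its analogue for ordinary coloring lies between $1.5$ and $2.37$. We do not determine either constant.

The proofs in~\cite{OAIl,GX,PW} pass to subgraphs whose connectivity is a multiple of $t$, and each such passage costs a multiple of $t$ colors. Our proof does not use highly connected subgraphs or linkages. It has two parts.

For small graphs, we run the decomposition of Reed and Seymour inside random samples. This gives a fractional coloring in which no set of vertices is often monochromatic, and such a coloring can be rounded with negligible loss. Rounding fractional colorings with small codegrees is also the method by which Norin and Steiner~\cite{NS} color graphs on at most $t(\log t)^{1/2-\eps}$ vertices with $(4+\eps)t$ colors. We show in addition that a precolored clique costs nothing, because its vertices help to connect the branch sets.

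For arbitrary graphs, we give each vertex a level, so that the higher neighbors of a set of small diameter can be contracted to a clique. We then divide the vertices and the colors among small sets and color these sets from the top level down.

Section~\ref{sec:small} treats small graphs. Section~\ref{sec:partitions} contains partition lemmas for graphs of bounded degree, Section~\ref{sec:levels} constructs the levels, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

We use the following notation. The numbers of vertices and edges of $G$ are $\mathsf v(G)$ and $\mathsf e(G)$, and $\mathsf e(X,Y)$ counts the edges between disjoint sets $X,Y$. We write $G[X]$ for an induced subgraph, $G\setminus X$ for $G[V(G)\setminus X]$, and $N(v)$ and $N[v]$ for open and closed neighborhoods. A vertex set is \emph{connected} if it induces a connected subgraph. For a weight function $w$, let $w(X)=\sum_{v\in X}w(v)$. Let $[k]=\{1,\ldots,k\}$ and $x^+=\max\{x,0\}$.

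From now on, $0<\eps<1/100$ is fixed, $\gamma=10^{-4}$, and $t$ is sufficiently large in terms of $\eps$. Implicit constants depend only on $\eps$. We use the minimax theorem, the Chernoff--Hoeffding bounds, the bounded differences inequality and the symmetric Local Lemma in their standard forms (see~\cite{AS,McD}).

\section{List coloring of small graphs}\label{sec:small}

The goal of this section is the following lemma, which is proved at its end.

\begin{lemma}\label{lem:small}
Let $A$ be a clique in a $K_t$-minor-free graph $G$, and suppose that $H=G\setminus A$ has at most $t^{1+\gamma}$ vertices. Let $t^{-\gamma/2}\le p\le1$, and let $U$ contain the vertices of $H$ independently, each with probability at most $p$. With probability at least $1-e^{-\sqrt t}$, the graph $H[U]$ is $L$-colorable for every list assignment $L$ satisfying
\[
 |L(v)|\ge p\bigl((\rho+15\eps)t-|N(v)\cap A|\bigr)\qquad(v\in U).
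\]
\end{lemma}

Throughout the section, $G,A,H$ are as in this lemma. Let $d(v)=|N(v)\cap A|<t$, and put
\[
 n=t^{1+\gamma},\quad s=\ceil{t^{2\gamma}},\quad \theta=t^{-4\gamma},\quad
 \beta=t^{-1+13\gamma},\quad \rho'=\rho+\eps.
\]

\subsection{Extending a complete model}

Let $F$ be a graph with positive vertex weights $w$, and let $N\subseteq V(F)$. An \emph{extension of $N$ in $F$} is a pair $(Z,Y)$ such that $Z$ is connected and meets $N$, the set $Y\subseteq Z\setminus N$ is independent, and $w(Z)\le\rho w(Y)$. In applications, $N$ is the neighborhood of a branch set, which can absorb $Z$ and give its color to $Y$.

The parity argument at the start of the next proof is due to Reed and Seymour~\cite{RS}.

\begin{lemma}\label{lem:path}
Let $F$ be a connected graph with positive vertex weights $w$. Let $\calN$ be a family of nonempty vertex sets, none of which has an extension in $F$. Then one of the following holds.
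\begin{enumerate}
\item Some vertex belongs to every member of $\calN$.
\item There is an induced path $P$ of positive even length, with ends $x,y$, such that every member of $\calN$ contains $x$ or $y$, and
\[
 w(V(P))+w(x)+w(y)\le\rho w(B),
\]
where $B$ is the side of the bipartition of $P$ containing $x$ and $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a minimal connected set meeting every member of $\calN$. We may assume that $|Z|\ge2$. Call $x\in Z$ a \emph{terminal} if it is not a cutvertex of $F[Z]$. By minimality, each terminal $x$ has a set $N_x\in\calN$ with $N_x\cap Z=\{x\}$.

Every induced path of $F[Z]$ between two terminals has even length. Indeed, the heavier side of an odd path omits one end $x$, and the path with this side would be an extension of $N_x$.

Suppose that $F[Z]$ has an induced odd cycle $C$. For a terminal $v\in V(C)$, let $P_v$ be the trivial path at $v$. For any other $v\in V(C)$, take a component of $F[Z]\setminus\{v\}$ that avoids $C$. It contains a terminal, and we let $P_v$ be a shortest path from $v$ to this terminal. These paths are disjoint, and the only edges between them are those of $C$. For some edge $uv$ of $C$, the lengths of $P_u$ and $P_v$ have equal parity. Together with $uv$ they form an odd induced path between terminals, a contradiction.

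Thus $F[Z]$ is bipartite, and one side $B$ contains all terminals. Let $b=w(B)$ and $a=w(Z\setminus B)$. Let $T$ be the set of leaves of any spanning tree of $F[Z]$, and let $x$ be its lightest member. All members of $T$ are terminals. Neither $(Z,B\setminus\{x\})$ nor $((Z\setminus T)\cup\{x\},Z\setminus B)$ is an extension of $N_x$, so
\begin{equation}\label{eq:stuck}
 a+b>\rho(b-w(x)),\qquad a+b-w(T\setminus\{x\})>\rho a.
\end{equation}
Since $\rho\ge2$, we get $w(T\setminus\{x\})<b-a<2w(x)$, and hence $|T|=2$. As every spanning tree is a path, $F[Z]$ is a path or a cycle. Terminals are nonadjacent, so it is a path $P$ of even length with ends $x,y$.

Put $z=w(x)+w(y)\le b$ and $\lambda=\rho-1$, and note that $\lambda=1+1/(2\lambda)$. Since $w(x)\le w(y)$, Inequalities~\eqref{eq:stuck} give
\[
 \lambda b<a+\rho z/2,\qquad \lambda a<b-z/2.
\]
The second of these implies
\[
 a+z<\frac b\lambda+\Bigl(1-\frac1{2\lambda}\Bigr)z\le\lambda b,
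\]
which is the inequality in (2). The two together imply $(\lambda-1/\lambda)b<(\rho-1/\lambda)z/2$. Hence $b<1.3z$ and $a<0.6z$, so $w(Z)<2z$. Therefore $(Z,\{x,y\})$ would be an extension of any member of $\calN$ that avoids $x$ and $y$.
\end{proof}

A set $D\subseteq V(H)$ is \emph{dense} if $\mathsf e(X,D\setminus X)\ge\theta|X||D\setminus X|$ for all $X\subseteq D$. A random set $Y$ is \emph{scattered} if $\Prob(T\subseteq Y)\le t^{2/3}\beta^{|T|}$ for every set $T$.

When Lemma~\ref{lem:path} is applied to a random sample, a few members of $\calN$ may have to be ignored. We reach them with the two ends found in a second sample.

\begin{lemma}\label{lem:move}
Let $D$ be dense with $|D|\ge t^{1-3\gamma}$, and let $w:D\to[1/t,1]$. Let $\calN$ be a family of fewer than $t$ subsets of $D$, each of size at least $\theta|D|$. There is a random pair $(Z,Y)$ with $Y$ scattered such that one of the following holds.
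\begin{enumerate}
\item For some fixed $N\in\calN$, the pair is always an extension of $N$ in $H[D]$.
\item The set $Z\subseteq D$ is always connected and meets every member of $\calN$, the set $Y\subseteq Z$ is nonempty and independent, and $w(Z)\le\rho'w(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell=\ceil{t^{9\gamma}}$, and let $R$ be the set of vertices obtained in $\ell$ independent uniform draws from $D$. Let $\widetilde R$ be an independent copy of $R$. Since $2\ell/|D|\le\beta$, any subset of $R\cup\widetilde R$ is scattered after conditioning on an event of probability at least $t^{-2/3}$.

Say that $R$ \emph{extends} $N$ if $N\cap R$ has an extension in $H[R]$. If this has probability at least $t^{-2/3}$ for some $N\in\calN$, then (1) holds. Assume otherwise. Then
\begin{equation}\label{eq:both}
 \Prob(R\text{ and }\widetilde R\text{ extend a common member of }\calN)\le t\cdot t^{-4/3}=t^{-1/3}.
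\end{equation}

With probability $1-o(1)$, the set $R$ has at least two vertices and meets every member of $\calN$. It is also connected with probability $1-o(1)$. To see this, grow a connected set from the first draw, adding each later draw that lies in its current closed neighborhood $X\subseteq D$. Since $D$ is dense, $|X|\ge\theta|D|$. Each draw decreases $|D\setminus X|$ by $\mathsf e(X,D\setminus X)/|D|\ge\theta^2|D\setminus X|$ in expectation. As $n(1-\theta^2)^{\ell-1}=o(1)$, we end with $X=D$ with probability $1-o(1)$, and then $R$ is connected.

When $R$ has these three properties, apply Lemma~\ref{lem:path} to $H[R]$ and the sets $N\cap R$ for which $R$ does not extend $N$. Define tuples $\xi,\zeta$ as follows, breaking ties by a fixed rule.
\begin{itemize}
\item In outcome (1), let $x$ be a heaviest vertex common to these sets, and let $x'$ be a neighbor of $x$ in $R$. Then $w(x')\le w(x)$, since otherwise $x'$ lies outside one of the sets and $(\{x,x'\},\{x'\})$ is an extension. Put $\xi=(x)$ and $\zeta=(x')$.
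\item In outcome (2), put $\xi=(x,y)$, and let $\zeta$ list the one or two vertices of $P$ adjacent to an end of $P$.
\end{itemize}
In both cases, each entry of $\xi$ has a neighbor in $\zeta$, and $\xi$ meets every $N\in\calN$ that $R$ does not extend. The \emph{type} of $R$ consists of the lengths of $\xi$ and $\zeta$ and the integer $\lfloor\log_{1+\eps}w(\xi)\rfloor$. There are $O(\ln t)$ types, so one of them has probability $\pi\ge t^{-\gamma}$.

Let $\nu$ be the law of $(\xi,\zeta)$ given this type, and let $\nu_1,\nu_2$ be its marginals. The pair consists of $j\le4$ distinct vertices of $R$, so $\nu\le\pi^{-1}(\ell/|D|)^j$ everywhere. The entropies of $\nu_1$ and $\nu_2$ sum to at most $j\ln|D|$. By Jensen's inequality,
\[
 \sum_{\nu(\xi,\zeta)>0}\nu_1(\xi)\nu_2(\zeta)
 \ge\exp\Bigl(\Ex_\nu\ln\frac{\nu_1(\xi)\nu_2(\zeta)}{\nu(\xi,\zeta)}\Bigr)
 \ge\frac{\pi}{\ell^4}.
\]
Let $\widetilde\xi$ be the first tuple of $\widetilde R$. With probability at least $\pi^3/\ell^4\ge t^{-40\gamma}$, both samples have the chosen type and $\nu(\widetilde\xi,\zeta)>0$. In that case, each entry of $\widetilde\xi$ has a neighbor in $\zeta$. By~\eqref{eq:both}, with probability at least $t^{-2/3}$ we have in addition that every member of $\calN$ meets $\xi$ or $\widetilde\xi$. Condition on this event.

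If $\xi=(x,y)$, let $Z$ consist of $V(P)$ and the entries of $\widetilde\xi$, and let $Y=B$. Then $w(Z)\le w(V(P))+(1+\eps)w(\xi)\le\rho'w(Y)$. Now suppose that $\xi=(x)$ and $\widetilde\xi=(\widetilde x)$. If $x$ and $\widetilde x$ are equal or adjacent, let $Z=\{x,\widetilde x\}$, and let $Y$ consist of a heaviest vertex of $Z$. Otherwise let $Z=\{x,x',\widetilde x\}$ and $Y=\{x,\widetilde x\}$. In both cases $w(Z)\le2w(Y)$. Thus (2) holds.
\end{proof}

\subsection{A spread independent set}

Let $Q=\lfloor(1+2\eps)t\rfloor$. A random proper partial coloring of $H$ with colors in $[Q]$ is \emph{$\kappa$-diffuse} if
\begin{itemize}
\item every color class has at most $s$ vertices,
\item any two vertices lie in a common class with probability at most $\kappa$, and
\item every nonempty set $T$ lies in one class with probability at most $t\kappa^{|T|}$.
\end{itemize}

\begin{lemma}\label{lem:run}
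Let $\kappa\ge t^{-0.3}$, and let $\phi$ be a $\kappa$-diffuse coloring that colors each $v$ with probability $y_v$. There is a $2\kappa$-diffuse coloring that colors each $v$ with probability $y_v'$, where
\[
 \sum_{v\in V(H)}\Bigl(\frac{1+y_vd(v)/Q}{\rho'}-y'_v\Bigr)^+\le t^{1-\gamma}.
\]
\end{lemma}

\begin{proof}
The laws of $2\kappa$-diffuse colorings form a compact convex set. By the minimax theorem, it suffices to find, for each $w:V(H)\to[1/t,1]$, such a coloring with
\begin{equation}\label{eq:weighted}
 \sum_vw(v)y'_v\ge\sum_vw(v)\frac{1+y_vd(v)/Q}{\rho'}-O(t^{1-2\gamma}).
\end{equation}
Here we use that rounding weights in $[0,1]$ up to $1/t$ changes each sum by at most $n/t$.

Independently of $\phi$, choose a uniformly random injection $a\mapsto c_a$ from $A$ to $[Q]$. Let $J_a=\phi^{-1}(c_a)\cap N(a)$ and $J=\bigcup_aJ_a$. Then $\Prob(v\in J)=y_vd(v)/Q$.

\step{1}{Constructing the eggs.}
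Adapting the terminology of~\cite{RS}, an \emph{egg} is a connected set of $G$ with a specified independent subset in $V(H)$, its \emph{yolk}. It is \emph{large} if its yolk has more than $s$ vertices. We maintain disjoint eggs, a partition of the other vertices into \emph{regions}, and a set of \emph{marked} edges of $H$. Each region has a set of \emph{active} eggs. These are pairwise adjacent, so there are fewer than $t$ of them.

The initial eggs are the sets $\{a\}\cup J_a$, with yolks $J_a$. They are all active in the single region $V(H)\setminus J$. While there is a nonempty region $D$, apply to it the first possible rule below.
\begin{enumerate}[label=(R\arabic*)]
\item If an active egg is large, make it inactive in $D$. If an active egg has fewer than $\theta|D|$ neighbors in $D$, mark the edges of $H$ between it and $D$, and make it inactive in $D$.
\item If $|D|<t^{1-3\gamma}$, mark all edges inside $D$, and turn each $v\in D$ into a new egg with yolk $\{v\}$.
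\item If $D$ is not dense, split it into two regions $X,D\setminus X$ that witness this. Mark the edges between them. Both inherit the active eggs of $D$.
\item Apply Lemma~\ref{lem:move} to the neighborhoods in $D$ of the active eggs, and sample $(Z,Y)$. In outcome (1), add $Z$ to the corresponding egg and $Y$ to its yolk. In outcome (2), make $Z$ a new egg with yolk $Y$, active in $D$. Remove $Z$ from $D$.
\end{enumerate}
An application of (R4) is a \emph{move} of the egg concerned. Yolks remain independent, since in outcome (1) the set $Y$ has no neighbor in the egg. There are at most $2n$ eggs and at most $n$ moves, and each egg makes at most $s+1$ moves. At the end, the yolks have total weight at least
\begin{equation}\label{eq:yolks}
 w(J)+\frac{w(V(H)\setminus J)}{\rho'}\ge\frac{w(V(H))+w(J)}{\rho'}.
\end{equation}

The regions in which a given egg is made inactive are disjoint, so (R1) marks at most $\theta n^2$ edges. Rule (R2) marks at most $nt^{1-3\gamma}$ edges, and (R3) at most $\theta n^2$. Thus at most $3t^{2-2\gamma}$ edges are marked.

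\step{2}{Coloring the yolks.}
After the construction, give each large egg a private color. Color the other eggs in order of creation from a further set of $\ceil{(1+\eps)t}$ colors. Each receives a uniformly random color not used on the eggs that were active in its region when it was created. An initial egg avoids the colors of the preceding initial eggs. There are always at least $\eps t$ choices. Hence, given the outcome of Step 1, any $e$ specified eggs have a common color with probability at most $(\eps t)^{1-e}$. Eggs that were ever active together in a region have different colors. Give each yolk the color of its egg.

We claim that every monochromatic edge $uv$ is marked. Suppose not. Its ends lie in distinct eggs, neither of them large. They are not both in $J$ and were not placed by the same application of (R2), so we may assume that $u$ entered its egg $X$ before $v$ was placed. Edges between different regions are marked. Hence $X$ was active in the region of $v$ just after $u$ was placed, and by (R1) it stayed active there until $v$ was placed. Thus the egg of $v$ has a different color from $X$, a contradiction.

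Uncolor the ends of all monochromatic edges. In expectation, this affects $O(t^{1-2\gamma})$ vertices, so~\eqref{eq:yolks} gives~\eqref{eq:weighted}. Finally, split each color class into as few classes of size at most $s$ as possible. At most $\ceil{(1+\eps)t}+2n/s\le Q$ colors are used.

\step{3}{Verifying that the coloring is $2\kappa$-diffuse.}
Two vertices of the same color lie in a common $J_a$, or lie in different eggs, or were added by the same move, or entered the same yolk at different times. The total probability is at most
\[
 \kappa+\frac1{\eps t}+nt^{2/3}\beta^2+(s+1)t^{2/3}\beta\le2\kappa.
\]

Now let $1\le|T|\le s$. Condition on the sets $J_a$, and let $T_0=T\cap J$. If $T$ is monochromatic and $T_0\ne\varnothing$, then $T_0$ lies in a single $J_a$. Number the eggs in order of creation. A \emph{pattern} specifies, for each vertex of $T\setminus T_0$, either that it is placed by (R2), or the number of its egg and the move of this egg that puts it in the yolk. Suppose that a pattern has $f$ vertices of the second kind and distributes $T$ over $e$ eggs. Each move is scattered conditional on the past. Hence the probability that the pattern occurs and $T$ is monochromatic is at most $(t^{2/3}\beta)^f(\eps t)^{1-e}$.

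We sum over patterns one vertex at a time. A vertex is placed by (R2), or joins one of at most $s$ eggs already mentioned, or joins one of at most $2n$ other eggs. It therefore contributes a factor of at most
\[
 \frac1{\eps t}+\Bigl(s+\frac{2n}{\eps t}\Bigr)(s+1)t^{2/3}\beta\le t^{-0.3}\le\kappa.
\]
So the conditional probability that $T$ is monochromatic is at most $\kappa^{|T\setminus T_0|}$ if $T_0\ne\varnothing$, and at most $\eps t\kappa^{|T|}$ otherwise. A given nonempty set $T_0$ lies in some $J_a$ with probability at most $t\kappa^{|T_0|}$. Summing over $T_0\subseteq T$ gives the required bound $t(2\kappa)^{|T|}$.
\end{proof}

\begin{definition}
A random set $I$ is \emph{$(\lambda,\delta)$-spread at $v$} if $\Prob(v\in I)>0$ and two independent copies $I_1,I_2$ of $I$, both conditioned to contain $v$, satisfy
\[
 \Ex\bigl[\lambda^{|I_1\cap I_2|-1}\bigr]\le1+\delta.
\]
\end{definition}

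For $\lambda\ge1$, this property is preserved if vertices are deleted from $I$ independently with prescribed probabilities, provided that $v$ is not always deleted.

\begin{lemma}\label{lem:spread}
There are a set $V'\subseteq V(H)$ omitting $O(t^{1-\gamma})$ vertices and a random independent set $I\subseteq V'$ with $|I|\le s$ such that, for every $v\in V'$, the set $I$ is $(t^{1/100},t^{-1/10})$-spread at $v$ and
\[
 \frac1{(\rho+10\eps)t-d(v)}\le\Prob(v\in I)\le\frac1t.
\]
\end{lemma}

\begin{proof}
The affine map $y\mapsto(1+yd(v)/Q)/\rho'$ has slope in $[0,1/2]$ and fixed point $y_v^*=Q/(\rho'Q-d(v))\ge1/3$. Start with the empty coloring and apply Lemma~\ref{lem:run} $\ceil{\log_2(2/\eps)}$ times. We obtain a $\kappa$-diffuse coloring, where $\kappa=t^{-1/4}$, with
\[
 \sum_v\bigl((1-\eps/2)y_v^*-y_v\bigr)^+\le2t^{1-\gamma}.
\]
The set $V'=\{v:y_v\ge(1-\eps)y_v^*\}$ therefore omits $O(t^{1-\gamma})$ vertices. Let $I$ be the set of vertices of $V'$ that have a color chosen uniformly from $[Q]$. Then $\Prob(v\in I)=y_v/Q$, and the stated bounds follow from $\rho'Q\le(\rho+6\eps)t$.

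Fix $v\in V'$, so $\Prob(v\in I)\ge1/(3t)$. For two conditioned copies, let $j=|I_1\cap I_2|-1$. A union bound over subsets of $I_1$ gives $\Prob(j\ge1)\le3s\kappa$ and $\Prob(j\ge i)\le3t(s\kappa)^i$. With $\lambda=t^{1/100}$, we get
\[
 \Ex[\lambda^j]-1\le3s\kappa\lambda^{10}+3t\sum_{i>10}(s\kappa\lambda)^i\le t^{-1/10}.\qedhere
\]
\end{proof}

\subsection{Rounding}

Let $I$ be a random subset of $V\subseteq V(H)$ with law $\mu$, and let $x_v=\Prob(v\in I)$. Given numbers $p_v\in(0,1]$, write $p(T)=\prod_{v\in T}p_v$. For $U\subseteq V$, define $\mu_U(T)=\mu(T)/p(T)$ if $T\subseteq U$, and $\mu_U(T)=0$ otherwise. Let $I_U$ be a random set whose law is proportional to $\mu_U$, with $I_U=\varnothing$ if $\mu_U=0$. Statements about the law of $I_U$ refer to a fixed $U$.

\begin{lemma}\label{lem:restrict}
Let $1\le\lambda_1,\lambda_2\le t^{1/100}$, $t^{-1/2}\le\delta\le1$, $0\le\delta'\le1/2$, $\delta''>0$ and $0<\eta<1/2$. Suppose that $|I|\le s$, and that for every $v\in V$ we have $x_v\le t^{-1+\gamma}$, $p_v\ge1/\lambda_1$, and $I$ is $(\lambda_1\lambda_2,\delta)$-spread at $v$. Let $U$ be a random set such that
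\begin{equation}\label{eq:independent}
 |\Prob(T\subseteq U)-p(T)|\le\delta'p(T)\qquad(T\subseteq V,\ |T|\le2s).
\end{equation}
Call $v\in U$ \emph{good} if $\Prob(v\in I_U)\ge(1-\eta)x_v/p_v$ and $I_U$ is $(\lambda_2,\delta'')$-spread at $v$. For each $v$, the probability that $v$ belongs to $U$ and is not good is $O((\delta+\delta')/\eta^2+\delta/\delta'')$.
\end{lemma}

\begin{proof}
Let $M$ be the total mass of $\mu_U$, and let
\[
 a=\frac{p_v}{x_v}\sum_{T\ni v}\mu_U(T),\qquad
 b=\frac{p_v^2}{x_v^2}\sum_{T,T'\ni v}\mu_U(T)\mu_U(T')\bigl(\lambda_2^{|T\cap T'|-1}-1\bigr).
\]
By~\eqref{eq:independent}, we have $\Ex M\ge1-\delta'$, $\Ex a\ge(1-\delta')p_v$, and
\[
 \Ex[\mu_U(T)\mu_U(T')]\le(1+\delta')\frac{\mu(T)\mu(T')}{p(T\cap T')}.
\]
Using the spread condition and $\lambda_1^j(\lambda_2^j-1)\le(\lambda_1\lambda_2)^j-1$, we obtain
\[
 \Ex M^2\le(1+\delta')\Bigl(1+2\lambda_1\sum_ux_u^2\Bigr),\quad
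 \Ex a^2\le(1+\delta')(1+\delta)p_v,\quad \Ex b\le2\delta.
\]
Here $\lambda_1\sum_ux_u^2\le\delta$, and $a=0$ if $v\notin U$. Thus $\Ex(M-1)^2$ and $\Ex(a-\mathbf 1_{v\in U})^2$ are both $O(\delta+\delta')$. If $M\le1+\eta/2$, $a\ge1-\eta/2$ and $b\le\delta''/2$, then $v$ is good. The lemma follows from Markov's inequality.
\end{proof}

The next proof uses equalizing coin flips, as is usual in the nibble method (see, for example,~\cite{Kahn}).

\begin{lemma}\label{lem:round}
Let $V\subseteq V(H)$, and let $k_v\ge t^{1-\gamma}$ be an integer for each $v\in V$. Let $I\subseteq V$ be a random independent set with $|I|\le s$. Suppose that, for every $v\in V$, we have $\Prob(v\in I)\ge1/k_v$ and $I$ is $(t^{1/200},t^{-1/20})$-spread at $v$. If $|L(v)|=k_v$ for all $v\in V$, then all but at most $t^{1-\gamma}$ vertices of $V$ can be properly colored from their lists.
\end{lemma}

\begin{proof}
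By deleting vertices from $I$ independently, assume that $x_v=1/k_v$. Let $\eta=t^{-3\gamma}$ and $\tau=t^{-1/100}$. We process the colors one at a time, keeping a set $U$ of remaining vertices, initially $V$. After $i$ colors of $L(v)$ have been processed, put $p_v=1-(1-\eta)i/k_v\ge\eta$. Define good vertices as in Lemma~\ref{lem:restrict}, with $\lambda_1=1/\eta$, $\lambda_2=2$ and $\delta''=\tau^2$. If $v$ is good, then $\Prob(u\in I_U\mid v\in I_U)\le\tau$ for all $u\ne v$.

To process a color $c$, put $r_v=(1-\eta)x_v/p_v$ if $c\in L(v)$, and $r_v=0$ otherwise. Sample $I_U$. Using independent coins, give each good $v\in I_U$ the color $c$ with probability $r_v/\Prob(v\in I_U)$, and discard each $v\in U$ that is not good with probability $r_v$. Remove the colored and discarded vertices from $U$. This step multiplies $p_v$ by $1-r_v$, so the sum of $r_v$ over all steps is at most $\ln(1/\eta)$.

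Conditional on the past, each $v\in U$ is removed with probability exactly $r_v\le t^{-1+4\gamma}$. Distinct $u,v\in U$ are both removed with probability at most $\tau r_v$. Let $T\subseteq U$ with $|T|\le2s$, and put $r(T)=\sum_{v\in T}r_v$. By inclusion--exclusion, both the probability that all of $T$ remains and the product $\prod_{v\in T}(1-r_v)$ lie between $1-r(T)$ and $1-r(T)+2s\tau r(T)$. Their ratio is thus $1+O(s\tau r(T))$. Multiplying over the steps shows that~\eqref{eq:independent} holds at all times, with
\[
 \delta'=O(s^2\tau\ln t)\le t^{-0.009}.
\]
By Lemma~\ref{lem:restrict}, at each step a given vertex is in $U$ and not good with probability $O(t^{-0.008})$. The expected number of discarded vertices is therefore $O(nt^{-0.008}\ln t)$. The expected final size of $U$ is at most $2\eta n$. The sum is less than $t^{1-\gamma}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
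The desired property passes to subsets of $U$, so assume that all inclusion probabilities equal $p$. Let $k_v=\ceil{p((\rho+13\eps)t-d(v))}\ge pt$. Let $f(U)$ be the least integer such that, for all lists of sizes $k_v$, all but at most $f(U)$ vertices of $H[U]$ can be properly colored from their lists.

Take $V'$ and $I$ from Lemma~\ref{lem:spread}. Apply Lemma~\ref{lem:restrict} to $U\cap V'$, with $p_v=p$, $\lambda_1=\lambda_2=t^{1/200}$, $\delta=t^{-1/10}$, $\delta'=0$, $\delta''=t^{-1/20}$ and $\eta=\eps$. In expectation, $O(t^{1-\gamma})$ vertices of $U$ are outside $V'$ or not good. Each good vertex satisfies $\Prob(v\in I_U)\ge1/k_v$. Lemma~\ref{lem:round}, applied to the good vertices, gives $\Ex f(U)=O(t^{1-\gamma})$. Adding or deleting one vertex changes $f(U)$ by at most one. By the bounded differences inequality, $f(U)=O(t^{1-\gamma})=o(pt)$ with probability at least $1-e^{-\sqrt t}$.

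Fix such a set $U$, and let $L$ be as in the lemma, with lists as small as permitted. Reserve each color independently with probability $\eps/2$. By the Chernoff bound and a union bound, in some outcome each list $L(v)$ has at least $\eps pt/4$ reserved colors and at least $k_v$ other colors. Color all but $f(U)$ vertices with unreserved colors, and give the remaining vertices distinct reserved colors.
\end{proof}

\section{Partitions of graphs of bounded degree}\label{sec:partitions}

For the rest of the paper, let
\begin{gather*}
 g=\ceil{1/\eps},\qquad r=\ceil{(\ln t)^2},\qquad m=\ceil{t^{\gamma/4}},\qquad K=(\ln t)^4,\\
 \Lambda=2+2r+2K/\eps,\qquad \Delta=8(4\Lambda)^{3g+1}t\ln t.
\end{gather*}
Both $\Delta/t$ and $\ln(\Delta^r)$ are at most $(\ln t)^{O(1)}$. A graph is \emph{tame} if it is $K_t$-minor-free and has maximum degree at most $\Delta$.

We need a weak form of the density bound of Kostochka and Thomason.

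\begin{theorem}[\cite{Kos,Tho}]\label{thm:density}
For large $t$, every $K_t$-minor-free graph $F$ satisfies $\mathsf e(F)\le(t\ln t)\mathsf v(F)$.
\end{theorem}

We also use the padded decomposition theorem of Conroy and Filtser, for balls of radius one.

\begin{theorem}[\cite{CF}]\label{thm:padded}
There is an absolute constant $C$ with the following property. For $t\ge3$, $d\ge C$ and every $K_t$-minor-free graph $F$, there is a random partition of $V(F)$ such that any two vertices in the same part are at distance at most $d$ in $F$, and each set $N[v]$ lies in one part with probability at least $1-C(\ln t)/d$.
\end{theorem}

To apply the Local Lemma, we make this partition local by the standard device of exponential clocks. Let $F$ be tame, and apply Theorem~\ref{thm:padded} with $d=r-1$. A \emph{cluster} is a set $C$ that occurs as a part with probability $y_C>0$. It has at most $\Delta^r$ vertices. Give the clusters independent exponential variables with rates $y_C$. A vertex $v$ is \emph{assigned} to $C$ if $C$ has the smallest variable among the clusters containing $v$, and $N[v]\subseteq C$. We call this a \emph{random clustering} of $F$. It has the following properties.
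\begin{enumerate}[label=(P\arabic*)]
\item Each $v$ is assigned with probability $\sum_{C\supseteq N[v]}y_C\ge1-\eps$.
\item Adjacent assigned vertices are assigned to the same cluster, since the cluster of each contains the other.
\item The assignment of $v$ depends only on the clusters containing $v$, and at most $\Delta^r$ vertices share a cluster with $v$.
\end{enumerate}

The first application divides the colors consistently along edges.

\begin{lemma}\label{lem:labels}
Let $F$ be tame, and let $L$ have lists of size at most $3t$. For each $v$, let at most $g+1$ subsets of $L(v)$ be specified. Some of the pairs $(v,c)$ with $c\in L(v)$ can be given labels from a set of size $gm$ so that the following hold.
\begin{enumerate}
\item If $uv\in E(F)$ and both $(u,c)$ and $(v,c)$ are labeled, their labels are equal.
\item For each specified $M\subseteq L(v)$, each label occurs on at least $((1-\eps)|M|-t^{0.9})/(gm)$ pairs $(v,c)$ with $c\in M$.
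\end{enumerate}
\end{lemma}

\begin{proof}
Independently for each color $c$, take a random clustering and give each cluster an independent uniform label. Label $(v,c)$ with the label of the cluster to which $v$ is assigned, if there is one. Then (1) follows from (P2). By (P1) and Hoeffding's inequality, (2) fails at a given vertex with probability at most $e^{-\sqrt t}$. By (P3), the Local Lemma applies.
\end{proof}

Clusters are too large for Lemma~\ref{lem:small}, so we divide them further. Random walks were used to find minors in graphs without sparse cuts by Krivelevich and Nenadov~\cite{KN}, among others. We include a proof for our range of parameters.

\begin{lemma}\label{lem:partition}
Let $F$ be tame with $\mathsf v(F)\le\Delta^r$, and let $(\ln t)^{-O(1)}\le\delta\le1$. Then $V(F)$ has a partition into sets of size at most $t^{1+\gamma}$ with at most $\delta t\,\mathsf v(F)$ edges between different sets.
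\end{lemma}

\begin{proof}
Let $\varphi=\delta t/\log_2(\Delta^r)$. While some part can be split into sets $X,Y$ with $\mathsf e(X,Y)<\varphi\min\{|X|,|Y|\}$, split it. A vertex is on the smaller side at most $\log_2(\Delta^r)$ times, so at most $\delta t\,\mathsf v(F)$ edges are cut. Suppose that a final part induces a graph $F'$ with $N>t^{1+\gamma}$ vertices. Its minimum degree is at least $\varphi$.

Consider the walk on $F'$ that moves along each incident edge with probability $1/(2\Delta)$, and otherwise stays in place. It is symmetric and lazy, and its conductance is at least $\Phi=\varphi/(2\Delta)$. By the bound of Sinclair and Jerrum~\cite{SJ}, its $j$-step transition probabilities differ from $1/N$ by at most $(1-\Phi^2/2)^j$. Hence, for some $h\le(\ln t)^{O(1)}$, all $(h-1)$-step transition probabilities are at most $2/N$. Let
\[
 \ell=\ceil{1000h^2(t\ln t)/\varphi}\le(\ln t)^{O(1)},\qquad M=\lfloor N/(100h^2\ell)\rfloor.
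\]
Independently for each $i\in[M]$, choose a uniform root and run $\ell$ independent walks of $h-1$ steps from it. A walk is \emph{clean} if it meets no walk with another index. Let $B_i$ be the union of the clean walks with index $i$. The sets $B_i$ are disjoint, and each is connected or empty.

Fix walks $P,P'$ with distinct indices $i,j$. Their last vertices are independent and uniform, so they are adjacent with probability at least $\varphi/N$. Condition on this event. A walk with a third index meets $P\cup P'$ with total probability at most $2M\ell h^2/N\le1/50$. Given also the walks with index $i$, the reversal of $P'$ is a random walk started at a uniform neighbor of the last vertex of $P$. It visits a given vertex with probability at most $1/\varphi+(h-1)/(2\Delta)\le h/\varphi$. Thus $P'$ meets a walk with index $i$ with probability at most $\ell h^2/\varphi=o(1)$, and the symmetric statement holds for $P$. So both walks are clean with conditional probability at least $0.9$.

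There are $\ell^2$ pairs $(P,P')$ with indices $i,j$. Two distinct pairs both have adjacent last vertices with probability at most $(2\Delta/N)^2$. By inclusion--exclusion, $B_i$ and $B_j$ are adjacent with probability at least
\[
 0.9\ell^2\varphi/N-\ell^4(2\Delta/N)^2\ge\ell^2\varphi/(2N).
\]
Some outcome therefore gives a minor with at most $M$ vertices and at least
\[
 \binom M2\frac{\ell^2\varphi}{2N}\ge M\frac{\ell\varphi}{500h^2}\ge2Mt\ln t
\]
edges. This contradicts Theorem~\ref{thm:density}.
\end{proof}

A \emph{window sequence} is a sequence of disjoint vertex sets, called \emph{windows}, each of size at most $t^{1+\gamma}$, such that every vertex of a window has at most $\eps t$ neighbors in earlier windows. Grouping vertices by weight, as in the next proof, is familiar from work on fractional fragility (see~\cite{Dvo}).

\begin{lemma}\label{lem:windows}
Every tame graph $F$ with $\mathsf v(F)\le\Delta^r$ has a random window sequence that covers each vertex with probability at least $1-3\eps$.
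\end{lemma}

\begin{proof}
By the minimax theorem, it suffices to find, for positive weights $w$ of total $1$, a window sequence that covers weight at least $1-3\eps$. Let $\Gamma=2\Delta/(\eps^2t)$. Classify the vertices by $\lfloor\log_\Gamma w(v)\rfloor$ modulo $g$, and delete the lightest class. It has weight at most $\eps$. The other vertices fall into groups such that weights differ by a factor of at most $\Gamma^g$ within a group, and of more than $\Gamma$ between groups.

Partition each group by Lemma~\ref{lem:partition}, with $\delta=\eps^2/(4\Gamma^g)$. List the parts so that groups of heavier vertices come first. The vertices with more than $\eps t/2$ neighbors in earlier groups have total weight at most $2\Delta/(\eps t\Gamma)=\eps$. In each group, at most a fraction $\eps/\Gamma^g$ of the vertices have more than $\eps t/2$ neighbors in other parts of the group. These vertices also have total weight at most $\eps$. Deleting both kinds leaves the required sequence.
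\end{proof}

\section{A level decomposition}\label{sec:levels}

Given a function $\sigma:V(G)\to\mathbb Z_{\ge0}$, we call $\sigma(v)$ the \emph{level} of $v$. A vertex is \emph{above} $k$ or \emph{below} $k$ if its level is greater or less than $k$, respectively. Let $d_k(v)$ be the number of neighbors of $v$ above $k$.

The next proof merges sets that have few common neighbors. A similar contraction is used by Norin and Postle~\cite{NP} for unbalanced bipartite graphs.

\begin{lemma}\label{lem:levels}
Every $K_t$-minor-free graph $G$ has a function $\sigma:V(G)\to\mathbb Z_{\ge0}$ with the following properties.
\begin{enumerate}
\item Each vertex $v$ has fewer than $\Delta$ neighbors of level at least $\sigma(v)-3g$.
\item Let $k$ be an integer, and let $C$ be a set of vertices below $k$, any two of which are joined by a path with at most $r$ vertices, all below $k$. There is a random set $C^\circ\subseteq C$, containing each vertex of $C$ with probability at least $1-2\eps$, such that $G\setminus C^\circ$ always has a complete model in which each $v\in C^\circ$ is adjacent to at least $d_k(v)-\eps t$ branch sets.
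\end{enumerate}
\end{lemma}

\begin{proof}
We start with $\sigma=0$ and raise vertices. For each $k\ge1$, we maintain an auxiliary forest $F_k$ on the vertices above $k$. Each of its edges is represented by a path of $G$ with the same ends, whose internal vertices have level exactly $k$. These paths are internally disjoint. The vertex sets of the components of $F_k$ are the \emph{$k$-parts}. The \emph{$k$-loss} of a vertex $v$ below $k$ is $d_k(v)$ minus the number of $k$-parts in which $v$ has a neighbor.

\step{1}{Raising vertices.}
Apply the following operations as long as possible.
\begin{enumerate}[label=(O\arabic*)]
\item If $v$ violates (1), increase its level by one.
\item If $v$ is below $k$, and either $d_k(v)\ge2t\ln t$ or its $k$-loss is at least $\eps t$, raise $v$ to level $k$.
\item Suppose that two distinct $k$-parts are joined by a path with between $1$ and $r$ internal vertices, all below $k$, and that fewer than $Kt$ vertices below $k$ have neighbors in both parts. Add to $F_k$ an edge represented by this path, and raise its internal vertices to level $k$.
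\end{enumerate}
When a vertex rises above $k$, it enters $F_k$ as an isolated vertex. If it was internal to a path representing an edge of $F_k$, we delete that edge.

\step{2}{Proving termination.}
At any moment, let $n_k$ be the number of vertices of level at least $k$. Fix $k\ge1$. The forest $F_k$ has at most $n_{k+1}$ edges, and at most $n_{k+1}$ edges have been deleted from it. Thus (O3) has been applied at most $2n_{k+1}$ times with this $k$. Only these applications increase $k$-losses, and each increases fewer than $Kt$ of them, by one.

Classify the vertices of level exactly $k$ by the reason for their last rise. At most $2rn_{k+1}$ were raised by (O3), and at most $2Kn_{k+1}/\eps$ because of their $k$-loss. At most $n_{k+1}$ were raised because $d_k(v)\ge2t\ln t$, by Theorem~\ref{thm:density} applied to these vertices together with those above $k$. By the same theorem, at most $(2t\ln t)n_{k-1-3g}/\Delta$ were raised by (O1). Hence
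\[
 n_k\le\Lambda n_{k+1}+\tfrac14(4\Lambda)^{-3g-1}n_{k-1-3g}.
\]
Let $M=\max_{k\in\mathbb Z}(4\Lambda)^kn_k$. For $k\ge1$, this inequality gives $(4\Lambda)^kn_k\le M/2$. It follows that $M=\mathsf v(G)$, so the levels stay bounded. Every operation raises a vertex, and thus the process terminates. At that time (1) holds.

\step{3}{Constructing the models.}
Let $k,C$ be as in (2), with $C\ne\varnothing$. Then $k\ge1$. Let $\mathcal P$ be the family of $k$-parts with a neighbor in $C$. Extend each $P\in\mathcal P$ to a connected set $X_P$ by adding the paths that represent its forest edges. These sets are disjoint and have no vertex below $k$.

Independently, each vertex below $k$ that has a neighbor above $k$ is \emph{selected} with probability $\eps$. A selected vertex chooses uniformly a $k$-part $P$ in which it has a neighbor, and joins $X_P$ if $P\in\mathcal P$.

Since (O3) does not apply, any two members $P,P'$ of $\mathcal P$ have at least $Kt$ common neighbors below $k$. Since (O2) does not apply, each of these joins $X_P$ with probability at least $\eps/(2t\ln t)$. Thus $X_P$ and $X_{P'}$ end up nonadjacent with probability at most $\exp(-\eps K/(2\ln t))\le t^{-3}$. Any $t$ members of $\mathcal P$ would therefore give a $K_t$ model, so $|\mathcal P|<t$. Consequently, all the sets $X_P$ are pairwise adjacent with probability at least $1/2$.

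Condition on this event, and let $C^\circ$ be the set of unselected vertices of $C$. Each vertex is selected with conditional probability at most $2\eps$, and each has $k$-loss less than $\eps t$. This proves (2).
\end{proof}

Fix $G$ and $\sigma$ as in Lemma~\ref{lem:levels}. By (1), any $3g$ consecutive levels induce a tame graph.

\begin{definition}
A \emph{$k$-layer} is a window sequence such that, for each window $W$, there is a complete model in $G\setminus W$ in which each $v\in W$ is adjacent to at least $d_k(v)-\eps t$ branch sets.
\end{definition}

\begin{lemma}\label{lem:layers}
If all vertices of $S$ have levels in $[k-2g,k)$, then $G[S]$ has $m$ $k$-layers such that each vertex of $S$ is covered by at least $(1-7\eps)m$ of them.
\end{lemma}

\begin{proof}
Take a random clustering of $G[S]$. Independently for each cluster $C$, take $C^\circ$ from Lemma~\ref{lem:levels} and a window sequence of $G[C]$ from Lemma~\ref{lem:windows}. Keep in these windows only the vertices of $C^\circ$ that are assigned to $C$. By (P2), concatenating these sequences over all clusters gives a $k$-layer. It covers each vertex with probability at least $1-6\eps$.

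Repeat this independently $m$ times. A given vertex is covered fewer than $(1-7\eps)m$ times with probability at most $e^{-2\eps^2m}$. By (P3), the Local Lemma applies.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $G$ be $K_t$-minor-free, and let all lists of $L$ have size $q=\ceil{(\rho+53\eps)t}\le3t$. Since $\eps$ is arbitrary, it suffices to show that $G$ is $L$-colorable. Take $\sigma$ from Lemma~\ref{lem:levels}.

For $k\in\mathbb Z$ and $0\le i,j<g$, define the \emph{slab}
\[
 S(k,i,j)=\{v:kg+j<\sigma(v)<(k+1)g+i\}.
\]
Its \emph{stage} is $k$, and its \emph{top} is $(k+1)g+i$. Slabs with different indices are regarded as distinct. A vertex of level $kg+a$, where $0\le a<g$, lies in $S(k,i,j)$ when $j<a$, in $S(k-1,i,j)$ when $i>a$, and in no other slab. It therefore lies in exactly $g(g-1)$ slabs. For each nonempty slab, with top $h$, fix $m$ $h$-layers as in Lemma~\ref{lem:layers}.

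\step{1}{Distributing the vertices.}
Independently, each vertex chooses a uniform slab containing it, and then a uniform layer of this slab that covers it. A given layer is chosen with probability at most
\[
 p=\frac1{(1-7\eps)g(g-1)m}\ge t^{-\gamma/2}.
\]
We claim that the choices can be made so that the following hold.
\begin{enumerate}[label=(E\arabic*)]
\item Let $W$ be a window in a layer of a slab with top $h$. The vertices of $W$ that chose this layer can be properly colored from any lists of sizes at least $p((\rho+16\eps)t-d_h(v))$.
\item For each vertex of a window in a layer, at most $2\eps pt$ of its neighbors in earlier windows of this layer chose the layer.
\item Let $0\le j<g$ and $(k-1)g\le\sigma(v)<kg+j$. Suppose that $d'$ neighbors of $v$ chose a slab of stage greater than $k$, and $d''$ chose one of the slabs $S(k,i,j)$, $0\le i<g$. Then
\[
 \frac{d'}g+d''\le\frac{d_{kg+j}(v)}{g-1}+t^{0.9}.
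\]
\end{enumerate}

Each instance of these conditions fails with probability at most $e^{-\sqrt t}$. For (E1), contract the model associated with $W$ to a clique $A$, delete all vertices outside $W\cup A$, and apply Lemma~\ref{lem:small}. For (E2), use the Chernoff bound.

In (E3), only neighbors $u$ above $kg+j$ contribute to the left side. If $\sigma(u)\ge(k+2)g$, the contribution is always $1/g$. If $(k+1)g\le\sigma(u)<(k+2)g$, its expectation is $1/g$, because the third index of the chosen slab is uniform given that its stage is $k$. If $kg+j<\sigma(u)<(k+1)g$, its expectation is $1/(g-1)$. There are fewer than $\Delta$ contributions, so Hoeffding's inequality gives the bound.

Each instance depends on the choices of at most $t^2$ vertices. The choice of $u$ affects only the instances of (E1) for the at most $g^2m$ windows containing $u$, and instances of (E2) and (E3) at neighbors of level at least $\sigma(u)-3g$. By Lemma~\ref{lem:levels}(1), these number at most $t^2$. The Local Lemma proves the claim. Fix such choices.

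\step{2}{Coloring one stage.}
We process the stages in decreasing order. At stage $k$, we color the vertices that chose a slab of that stage. Before doing so, we have a set $L_i(v)\subseteq L(v)$ for each $0\le i<g$ and each $v$ with $kg\le\sigma(v)<(k+1)g+i$, satisfying the following conditions.
\begin{enumerate}[label=(C\arabic*)]
\item No colored neighbor of $v$ has a color in $L_i(v)$.
\item $L_i(u)\cap L_{i'}(v)=\varnothing$ whenever $uv\in E(G)$, $i\ne i'$ and both sets are defined.
\item $|L_i(v)|\ge\bigl(q-7\eps t-d_{(k+1)g+i}(v)\bigr)/g$.
\end{enumerate}
For large $k$, these conditions are vacuous.

Let $F$ be the tame graph induced by the levels in $[(k-1)g,(k+2)g)$. For $v\in V(F)$, let $M(v)$ be the set of colors in $L(v)$ not yet used on a neighbor of $v$. Apply Lemma~\ref{lem:labels} to $F$, specifying $M(v)$ and all the sets $L_i(v)$ that are defined. Use the labels $(j,\ell)$, where $0\le j<g$ and $\ell\in[m]$.

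Suppose that $v$ chose the $\ell$th layer of $S(k,i,j)$, and let $h=(k+1)g+i$. We allow $v$ the colors $c\in L_i(v)$ for which $(v,c)$ has label $(j,\ell)$. Since $v$ is covered by an $h$-layer, $d_h(v)\le(1+\eps)t$. Also $1/(g^2m)\ge(1-8\eps)p$. By (C3), the number of allowed colors is at least
\[
 \frac{(1-\eps)|L_i(v)|-t^{0.9}}{gm}
 \ge\frac{q-11\eps t-d_h(v)}{g^2m}
 \ge p\bigl((\rho+18\eps)t-d_h(v)\bigr).
\]
By (C1), these colors cause no conflict with earlier stages. By (C2) and Lemma~\ref{lem:labels}(1), adjacent vertices with different triples $(i,j,\ell)$ have disjoint sets of allowed colors. We may therefore treat the layers separately. Within a layer, color the vertices that chose it window by window. By (E2), each vertex loses at most $2\eps pt$ allowed colors to earlier windows, so (E1) provides the coloring.

\step{3}{Preparing the next stage.}
Let $0\le j<g$ and $(k-1)g\le\sigma(v)<kg+j$. Define the new set $L_j(v)$ to consist of the colors $c\in M(v)$ such that $(v,c)$ has a label with first entry $j$ and no neighbor of $v$ received $c$ at stage $k$. Then (C1) holds, and (C2) follows from Lemma~\ref{lem:labels}(1).

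To check (C3), put $d=d_{kg+j}(v)$. We may assume that $d\le q$. With $d',d''$ as in (E3), we have $|M(v)|\ge q-d'$. If a neighbor of $v$ received $c$ at stage $k$ and the label of $(v,c)$ has first entry $j$, then this neighbor chose a slab $S(k,i,j)$. Hence
\begin{align*}
 |L_j(v)|&\ge\frac{(1-\eps)(q-d')-t^{0.9}}g-d''\\
 &\ge\frac{(1-\eps)q}g-\frac d{g-1}-2t^{0.9}
 \ge\frac{q-7\eps t-d}g.
\end{align*}
Thus (C1)--(C3) hold before stage $k-1$.

After stage $-1$, every vertex has been colored. This gives an $L$-coloring of $G$ and completes the proof of Theorem~\ref{thm:main}.\qed

\begin{remark}
The value of $\rho$ comes only from the two extra weights $w(x)+w(y)$ in Lemma~\ref{lem:path}(2), which pay for the second sample in Lemma~\ref{lem:move}. A version of Lemma~\ref{lem:move} with $2$ in place of $\rho$ would show, by the rest of the proof, that the answer to Problem~\ref{prob} is $2$. We have not proved such a version, and moves that change several eggs at once may be needed.
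\end{remark}

\begingroup
\small
\sloppy
\endgroup
\end{document}
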